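\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\res}{\mathbf{k}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\G}{\mathcal{G}}
\DeclareMathOperator{\Gor}{Gor}
\DeclareMathOperator{\Ter}{Ter}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{The dimension of the moduli stack of Gorenstein curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, in characteristic zero and in every genus $g\geq 2$, the dimension of the moduli stack of integral Gorenstein curves. It is $3g-3$ for $g\leq 29$, and $3g-4+q(q-9)/2$ with $q=\lfloor g/3\rfloor$ for $g\geq 30$. In both ranges exactly one irreducible component has this dimension. We also solve the problem for reduced curves, with any bound on the number of their components, and obtain the dimension of the Hilbert scheme of integral canonical curves. The proof describes a Gorenstein singularity by a dual generator of an Artin algebra and reduces the count of parameters to a sharp inequality for symmetric numerical semigroups.
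\end{abstract}

\maketitle

\section{Introduction}

A smooth curve of genus $g\geq 2$ depends on $3g-3$ parameters, and a singular curve may depend on many more. In \cite{Mum75}, Mumford builds families of integral curves that are too large to lie in the closure of $\mathcal M_g$, thereby proving that non-smoothable curves exist. His curves are not Gorenstein. Gorenstein curves, whose dualizing sheaf is a line bundle, are the ones to which the classical theory of canonical curves extends, and it is natural to ask how much of this pathology survives for them.

\medskip
{\sc Question A}: What is the dimension of the moduli stack of Gorenstein curves of arithmetic genus $g$?

\medskip
{\sc Question B}: Which irreducible components reach this dimension, and for which $g$ do the smooth curves form one of them?
\medskip

Ishii \cite{Ish80} introduces the moduli spaces of subrings, called territories, that parametrize the singularities with a given normalization. Bozlee, Guevara and Smyth \cite{BGS23} use them to stratify the moduli of reduced curves; see \cite{Boz24,Boz26} for applications to connectedness. This turns Question A into a problem on the dimension of territories, but does not compute it. For pointed Gorenstein curves with a fixed symmetric Weierstrass semigroup, dimension estimates can be found in \cite{CFV18}.

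The closest earlier result is due to Stevens \cite{Ste25}. He shows, by counting parameters, that the cone over $2g-2$ general self-associated points of $\mathbb P^{g-2}$ is a non-smoothable Gorenstein singularity for $g\geq 11$. These cones provide lower bounds for Question A. As far as we know, no matching upper bound was available, even asymptotically.

\bigskip
We answer both questions for reduced curves over an algebraically closed field $\res$ of characteristic zero. Let $\G_g^\rho$ be the stack of connected reduced projective Gorenstein curves of arithmetic genus $g$ with at most $\rho$ irreducible components, so that $\G_g^1$ parametrizes integral curves. Theorem~\ref{main} states that
$$
\dim \G_g^\rho=
\begin{cases}
3g-3, & \text{if } q\leq 9,\\[2pt]
3g-4+\dfrac{q(q-9)}2, & \text{if } q\geq 10,
\end{cases}
\qquad q=\min\left\{g-1,\left\lfloor\frac{g+\rho-1}{3}\right\rfloor\right\}.
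$$
In the first case the closure of $\mathcal M_g$ is the only component of maximal dimension. In the second case we list all such components. Their general curve has a single singular point, which is the cone over $2q$ self-associated points of $\mathbb P^{q-1}$. The extremal singularities are thus the known ones, and our contribution is the proof that no other Gorenstein singularity does as well.

Section 2 describes Gorenstein singularities by means of dual generators and shows that their number of parameters can be bounded using any one dual generator. In Section 3 we choose one that degenerates, and arrive at an invariant $\tau(S)$ of symmetric numerical semigroups. Section 4 contains the main estimate, Theorem~\ref{semigroup}. In Section 5 we deduce the sharp bound for a single singularity, Theorem~\ref{local}, and then the global result. Section 6 works out the integral, reduced and canonically embedded cases.

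\section{Gorenstein singularities and dual generators}

Set $\overline R=\res[\![t_1]\!]\times\dots\times\res[\![t_r]\!]$. A curve singularity with $r$ branches is a local $\res$-algebra $A\subset \overline R$ of finite codimension $\delta\geq 1$. Its conductor has the form $\mathfrak c=(t_1^{c_1})\times\dots\times(t_r^{c_r})$, and the positive integers $c_i$ are its conductances. We use the following classical facts, see \cite[IV.9--11]{Ser88}. The canonical module $K_A$ consists of the meromorphic differentials $\eta$ such that $\sum_i\Res_{t_i=0}(a\eta)=0$ for all $a\in A$. The ring $A$ is Gorenstein, that is, $K_A$ is free of rank one, if and only if $\sum c_i=2\delta$. In that case a generator of $K_A$ has a pole of order exactly $c_i$ on the $i$-th branch.

Fix a vector $\cc=(c_1,\dots,c_r)$ of positive integers with sum $2\delta$, and consider the Artin algebra
$$P=\overline R/\mathfrak c=\res[t_1]/(t_1^{c_1})\times\dots\times\res[t_r]/(t_r^{c_r}).$$
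We denote its radical by $J$ and its socle by $Q=(0:J)$. A linear form $\omega\in P^*$ is a \emph{dual generator} if it generates $P^*$ as a $P$-module or, equivalently, if the bilinear form $(a,b)\mapsto\omega(ab)$ is non-degenerate. Orthogonality in $P$ always refers to this form. Note that $J^\perp=Q$.

\begin{definition}
Let $\Omega\subset P^*$ be the set of dual generators $\omega$ with $\omega(1)=0$. Let $\Ter(\cc)$ be the projective variety of $\delta$-dimensional unital subalgebras $B\subset P$ contained in $\res+J$. We set
$$L(\omega)=\{B\in\Ter(\cc)\mid \omega(B)=0\},\qquad \Gor(\cc)=\bigcup_{\omega\in\Omega}L(\omega).$$
\end{definition}

Varieties are allowed to be reducible or empty. The set $\Omega$ is dense and open in a hyperplane of $P^*$, so it is irreducible of dimension $2\delta-1$. Write $B^0\subset P^*$ for the $\delta$-dimensional space of linear forms vanishing on $B$. Then $B\in\Gor(\cc)$ means that $B^0$ contains a dual generator, hence $\Gor(\cc)$ is open in $\Ter(\cc)$. Every $B\in L(\omega)$ satisfies $B=B^\perp$. The next lemma identifies $\Gor(\cc)$ with the territory of Gorenstein singularities with conductances $\cc$, in the language of \cite{BGS23}.

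\begin{lemma}\label{dictionary}
The map $A\mapsto A/\mathfrak c$ is a bijection from the set of Gorenstein singularities $A\subset\overline R$ with conductances $\cc$ onto $\Gor(\cc)$.
\end{lemma}

\begin{proof}
The residue pairing identifies $P^*$ with the polar parts of differentials having poles of order at most $c_i$. Dual generators correspond to poles of order exactly $c_i$. If $A$ is Gorenstein with conductances $\cc$, then $A/\mathfrak c\in\Ter(\cc)$, and the polar part of a generator of $K_A$ is an element of $\Omega$ vanishing on $A/\mathfrak c$.

Conversely, take $B\in L(\omega)$, let $A\subset\overline R$ be its preimage and let $\eta$ be a differential with polar part $\omega$. The regular differentials are the elements of $\mathfrak c\eta$, and $K_A/\mathfrak c\eta=B^0$. Since $B\omega\subset B^0$ and both spaces have dimension $\delta$, we get $K_A=A\eta$. Hence $A$ is Gorenstein. Its conductor contains $\mathfrak c$ and has colength $2\delta$, so it equals $\mathfrak c$.
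\end{proof}

The following result allows us to choose the dual generator freely.

\begin{proposition}\label{anyomega}
Assume that $\Gor(\cc)\neq\emptyset$. For every $\omega\in\Omega$ the variety $L(\omega)$ is non-empty and
$$\dim\Gor(\cc)\leq \delta-1+\dim L(\omega).$$
Equality holds for general $\omega$.
\end{proposition}

\begin{proof}
Consider $Y=\{(B,\omega)\in\Ter(\cc)\times\Omega\mid\omega(B)=0\}$. It is an open subset, meeting every fiber, of the vector bundle over $\Gor(\cc)$ with fibers $B^0$. Therefore $\dim Y=\dim\Gor(\cc)+\delta$, and the irreducible components of $Y$ are the preimages of those of $\Gor(\cc)$. The projection $Y\to\Omega$ is proper with fibers $L(\omega)$. It is thus enough to prove that each component $Y'$ of $Y$ maps onto $\Omega$.

The image $Z$ of $Y'$ is closed and irreducible. Take a smooth point $\omega\in Z$ and a pair $(B,\omega)\in Y'$. Since $Z$ contains $B^0\cap\Omega$, the tangent space $T_\omega Z\subset P^*$ contains $B^0$. Moreover, $Y'$ and $Z$ are stable under the connected group of changes of the coordinates $t_i$. The Lie algebra of this group consists of the derivations $f\theta$, where $f\in P$ and
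$$\theta(a_1,\dots,a_r)=(t_1a_1',\dots,t_ra_r').$$
Hence $T_\omega Z$ also contains the linear forms $a\mapsto\omega(f\theta(a))$.

Suppose that $a\in P$ is annihilated by $T_\omega Z$. Then $a\in B$, and $\theta(a)=0$ because $\omega$ is a dual generator. In characteristic zero this forces every $a_i$ to be constant. As $B\subset\res+J$, all these constants agree. Therefore $\dim T_\omega Z\geq 2\delta-1$ and $Z=\Omega$.
\end{proof}

Recall that the Lagrangian, i.e. maximal isotropic, subspaces of a non-degenerate quadratic space of dimension $2q\geq2$ form a smooth projective variety with two components, both of dimension $\binom q2$. If $q\geq2$, every isotropic vector lies in a member of each component.

\begin{lemma}\label{lagrangian}
Assume that $c_i\geq2$ for all $i$, and fix $\omega\in\Omega$. Given a Lagrangian subspace $V$ of $J/Q$, with preimage $\widetilde V\subset J$, set
$$B_V=\res\oplus(\widetilde V\cap\ker\omega).$$
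Then $V\mapsto B_V$ is an injective morphism to the Grassmannian of $\delta$-dimensional subspaces of $P$. Its image contains $L(\omega)$, and equals $L(\omega)$ if $c_i\leq3$ for all $i$.
\end{lemma}

\begin{proof}
We have $Q=J^\perp\subset J$, so $J/Q$ is non-degenerate of dimension $2(\delta-r)$ and $\dim\widetilde V=\delta$. Since $\omega(Q)\neq0$, we get $\dim B_V=\delta$ and $\widetilde V=(B_V\cap J)+Q$. This proves the first assertion.

Take $B\in L(\omega)$. The space $\widetilde V=(B\cap J)+Q$ is isotropic and strictly contains $B\cap J$, which has dimension $\delta-1$. Hence $\dim\widetilde V=\delta$ and $B=B_V$ for $V=\widetilde V/Q$. Finally, if all $c_i\leq3$, then $J^2\subset Q$. The product of two elements of any $\widetilde V$ then lies in $Q\cap\ker\omega$, so $B_V$ is a subalgebra.
\end{proof}

We write $(3^{2q})$ for the vector with $2q$ entries equal to $3$. Here $r=2q$ and $\delta=3q$.

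\begin{proposition}\label{model}
For $q\geq2$, the variety $\Gor(3^{2q})$ is irreducible of dimension $\binom q2+3q-1$. Its general point corresponds to the vertex of the cone over $2q$ self-associated points of $\mathbb P^{q-1}$ in linearly general position.
\end{proposition}

\begin{proof}
The dimension is given by Proposition~\ref{anyomega} and Lemma~\ref{lagrangian}. On $J/Q=\res^{2q}$ the quadratic form is $\sum\alpha_iv_i^2$, where $\alpha_i=\omega(t_i^2)$. The bundle of Lagrangian subspaces over $\Omega$ is smooth and proper with connected fibers over the discriminant double cover of $\Omega$. This cover is irreducible because $\alpha_1\cdots\alpha_{2q}$ is not a square. Hence the bundle and its image $\Gor(3^{2q})$ are irreducible.

After a change of coordinates $t_i\mapsto t_i+\gamma_it_i^2$ we may assume that $\omega(t_i)=0$ for all $i$. Then $B_V$ is graded, and the corresponding singularity is the completion of a graded ring with Hilbert function $1,q,2q-1,2q,2q,\dots$ and with $V$ in degree one. The coordinates of $\res^{2q}$ restrict to $2q$ linear forms on $V$. For general $(V,\omega)$, any $q$ of them are independent. Indeed, this open condition holds when $V$ is the space of values of the polynomials of degree less than $q$ at distinct scalars $p_1,\dots,p_{2q}$, and $\alpha_i=\prod_{j\neq i}(p_i-p_j)^{-1}$.

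We thus get $2q$ points of $\mathbb P^{q-1}$ in linearly general position, and the isotropy of $V$ says that they are self-associated. By Castelnuovo's lemma they impose at least $\min\{2q,j(q-1)+1\}$ conditions on forms of degree $j$. Hence $V$ generates our graded ring, which is their homogeneous coordinate ring.
\end{proof}

\begin{remark}
The relation between self-associated points, Lagrangian subspaces and the Gorenstein property is classical, as is the number $\binom q2$ of moduli of these points. See \cite{EP00} for an account, and \cite{Ste25} for the cones as curve singularities.
\end{remark}

\section{Using semigroups to bound the number of parameters}

Let $S\subset\mathbb N$ be a numerical semigroup of genus $\delta\geq 1$, that is, with $\delta$ gaps. Its multiplicity $m$ is its least positive element. We say that $S$ is symmetric if $F=2\delta-1$ is a gap. In that case, for every integer $x$, exactly one of $x$ and $F-x$ belongs to $S$.

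\begin{definition}
Let $S$ be symmetric. For $n\in S$, set $D_n=\{s\in S\mid n-s\in S\}$. Let $T_n$ be the vector space of functions $\lambda\colon D_n\to\res$ such that
\begin{enumerate}
\item[(i)] $\lambda(s+s')=\lambda(s)+\lambda(s')$ whenever $s,s'\in S$ and $s+s'\in D_n$,
\item[(ii)] $\lambda(n)=0$.
\end{enumerate}
We define
$$\tau(S)=\sum_{n\in S,\ n<F}\dim_\res T_n.$$
\end{definition}

Spaces of this kind also occur in Buchweitz's description of the infinitesimal deformations of monomial curves \cite{Buc80}. In the next proof we first make all the branches collide, and then use the stratification of territories by semigroups, which goes back to \cite{Ish80}.

\begin{theorem}\label{degeneration}
If $\Gor(\cc)\neq\emptyset$, there is a symmetric semigroup $S$ of genus $\delta$ and multiplicity $m\geq r$ such that
$$\dim\Gor(\cc)\leq\delta-1+\tau(S).$$
\end{theorem}

\begin{proof}
Choose distinct $p_1,\dots,p_r\in\res$. For $u\in\res$, set
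$$f_u=\prod_{i=1}^r(t-up_i)^{c_i},\qquad h_u=\prod_{i=1}^r(t-up_i),\qquad P_u=\res[t]/(f_u).$$
All the algebras $P_u$ have basis $1,t,\dots,t^F$. Let $\omega_u$ be the coefficient of $t^F$ in this basis. It vanishes at $1$, and it is a dual generator because $\omega_u(t^it^j)$ is $0$ for $i+j<F$ and $1$ for $i+j=F$. Let $L_u$ be the scheme of $\delta$-dimensional unital subalgebras of $P_u$ contained in $\res+h_uP_u$ and in $\ker\omega_u$. Both subspaces have constant dimension, so the $L_u$ are the fibers of a projective morphism to $\mathbb A^1$.

For $u\neq0$ there is an isomorphism $P_u\cong P$ sending $h_uP_u$ to $J$. By Proposition~\ref{anyomega}, $L_u$ is non-empty of dimension at least $\dim\Gor(\cc)-\delta+1$. By semicontinuity the same holds for $L_0$.

The Grassmannian of $\delta$-dimensional subspaces of $P_0=\res[t]/(t^{2\delta})$ is a finite union of Schubert cells. The cell attached to a set of exponents $\Sigma\subset\{0,\dots,F\}$ consists of the subspaces with a basis
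$$t^s+\sum_{s<b\leq F,\ b\notin\Sigma}x_{s,b}\,t^b,\qquad s\in\Sigma.$$
Choose a cell whose intersection $X$ with $L_0$ has dimension $\dim L_0$. Rescaling $t$ preserves $X$ and acts on the coordinates $x_{s,b}$ with positive weights $b-s$. Hence every component of $X$ contains the origin $B=\langle t^s\mid s\in\Sigma\rangle_\res$, and $\dim X\leq\dim T_BX$. Since $B\in L_0$, the set $S=\Sigma\cup\{2\delta,2\delta+1,\dots\}$ is a semigroup of genus $\delta$ and multiplicity at least $r$, and $F\notin S$. So $S$ is symmetric.

A vector of $T_BX$ is a linear map $\psi\colon B\to P_0/B$, with $\psi(t^s)=\sum_{b>s}x_{s,b}t^b$, that satisfies
$$\psi(aa')=a\psi(a')+a'\psi(a),\qquad\omega_0\circ\psi=0.$$
By symmetry, the pairs $(s,b)$ with $s\in S$, $b\notin S$ and $b>s$ are exactly the pairs $(s,s+F-n)$ with $n\in S$, $n<F$ and $s\in D_n$. Set $\lambda_n(s)=x_{s,s+F-n}$. If $s+s'\in D_n$, the coefficient of $t^{s+s'+F-n}$ in $\psi(t^st^{s'})$ gives $\lambda_n(s+s')=\lambda_n(s)+\lambda_n(s')$. Also, $\lambda_n(n)=\omega_0(\psi(t^n))=0$. Thus $\psi\mapsto(\lambda_n)_n$ embeds $T_BX$ in $\bigoplus_{n<F} T_n$.
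\end{proof}

\begin{example}
For $S=\langle5,6\rangle$ we have $\delta=10$ and $F=19$. The only non-zero spaces $T_n$ with $n<F$ are $T_{11}$, $T_{16}$ and $T_{17}$, and $\tau(S)=3$.
\end{example}

\begin{example}
For $q\geq2$, let $S=\langle 2q,2q+1,\dots,3q-1\rangle$. Then $\delta=3q$, and every element below $F=6q-1$ is a sum of at most two generators. Each pair of distinct generators contributes $1$ to $\tau(S)$, so $\tau(S)=\binom q2$. The number $\delta-1+\tau(S)$ is exactly the dimension found in Proposition~\ref{model}.
\end{example}

\section{Estimating $\tau(S)$ for symmetric semigroups}

In this section $S$ is a symmetric semigroup of genus $\delta$ and multiplicity $m$, $F=2\delta-1$, and $G$ is the set of minimal generators of $S$. All intervals are intervals of integers. If $\delta\geq2$, then $m\leq\delta$, and by symmetry $[m,F-m]$ contains $\delta-m$ elements of $S$ and $\delta-m$ gaps.

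\subsection{Ordering the generators}

Fix a total order $\preceq$ on $G$. We say that a pair $(a,s)\in G\times S$ is \emph{free} if $a+s<F$ and $s$ is not a sum, possibly empty, of generators $a'\preceq a$. Without the last condition, the number of these pairs would be Pflueger's effective weight \cite{Pfl18}, which is too large for our purposes.

\begin{lemma}\label{free}
For any order on $G$, the number of free pairs is at least $\tau(S)$. In particular, if $\delta\geq2$, then $\tau(S)\leq\binom{\delta-m}2$.
\end{lemma}

\begin{proof}
A function $\lambda\in T_n$ is determined by its values on $G\cap D_n$. Let $n<F$ and $a\in G\cap D_n$. If $(a,n-a)$ is not free, then $n$ is the sum of a positive multiple of $a$ and of generators preceding $a$. As $\lambda(n)=0$ and the characteristic is zero, $\lambda(a)$ is determined by the values of $\lambda$ at earlier generators. Hence $\dim T_n$ is at most the number of free pairs with sum $n$.

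For the usual order of the integers, a free pair satisfies $m\leq a<s<F-m$. The second assertion follows.
\end{proof}

For small $m$ we need a better bound, which we obtain by averaging over orders. Let $W=\{w\in S\mid w-m\notin S\}$ be the Ap\'ery set, and let $N\subset W$ consist of those elements that are sums of exactly two generators, not necessarily distinct. For an integer $x$, set
$$\sigma(x)=\#\{w\in W\mid w\leq x\},\qquad \nu(x)=\#\{w\in N\mid w\leq x\}.$$
Both $\sigma$ and $\sigma-\frac23\nu$ are non-decreasing. Counting residue classes modulo $m$ shows that $\sigma(x)=\#(S\cap[x-m+1,x])$. By symmetry,
\begin{equation}\label{sym}
\sigma(x)+\sigma(F+m-1-x)=m.
\end{equation}
Let $\Gamma$ be the set of gaps in $[m,F-m]$, and let $\Gamma'=\{b\in\Gamma\mid b\not\equiv F \bmod m\}$.

\begin{proposition}\label{average}
If $F>2m$, then
\begin{equation}\label{key}
2\tau(S)\leq\sum_{b\in\Gamma}\sigma(b)-\frac23\sum_{b\in\Gamma'}\nu(b)-\#\{a\in G\mid 2a<F\}.
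\end{equation}
\end{proposition}

\begin{proof}
Put $m$ first and order the other generators uniformly at random. We bound the expected number of free pairs. A pair $(a,s)$ with $s\in m\mathbb N$ is never free. The map $s\mapsto F-s$ is a bijection from $\{s\in S\setminus m\mathbb N\mid s<F-m\}$ onto $\Gamma'$, so at most $\#\Gamma'$ free pairs have $a=m$.

Set $W'=W\setminus\{0\}$, which contains $G\setminus\{m\}$. Each $s\in S\setminus m\mathbb N$ is uniquely of the form $w+lm$ with $w\in W'$ and $l\geq0$. For a generator $a\neq m$, the probability that $(a,w+lm)$ is free is at most
$$p(a,w)=\begin{cases}0,&\text{if } w=a,\\ 1/2,&\text{if } w\in G\setminus\{a\},\\ 2/3,&\text{if } w\in N,\\ 1,&\text{otherwise.}\end{cases}$$
For the third line, note that two given generators are both $\preceq a$ with probability at least $1/3$. Extend $p$ to $W'\times W'$ by setting $p(u,w)=0$ for $u\notin G$, and define $\ell(u,w)=\#\{l\geq0\mid u+w+lm<F\}$. Lemma~\ref{free} gives
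$$\tau(S)\leq\#\Gamma'+\sum_{u,w\in W'}p(u,w)\,\ell(u,w).$$

Let $\kappa(u)=1/3$ for $u\in N$ and $\kappa(u)=1$ otherwise. In every case we have $p(u,w)+p(w,u)\leq\frac12(\kappa(u)+\kappa(w))$. Since $\ell$ is symmetric and $p$ vanishes on the diagonal,
\begin{align*}
2\sum_{u,w}p(u,w)\ell(u,w)&\leq\sum_{u\neq w}\kappa(u)\ell(u,w)\\
&\leq\sum_{u,w}\kappa(u)\ell(u,w)-\#\{a\in G\setminus\{m\}\mid2a<F\}.
\end{align*}
For fixed $u$, the sum $\sum_w\ell(u,w)$ counts the elements $b=F-w-lm$ of $\Gamma'$ larger than $u$. Hence the last double sum equals $\sum_{b\in\Gamma'}(\sigma(b)-1-\frac23\nu(b))$, and
\begin{equation}\label{almost}
2\tau(S)\leq\#\Gamma'+\sum_{b\in\Gamma'}\Big(\sigma(b)-\frac23\nu(b)\Big)-\#\{a\in G\setminus\{m\}\mid2a<F\}.
\end{equation}

Finally, $\Gamma\setminus\Gamma'$ consists of the numbers $F-m,F-2m,\dots$ that exceed $m$. The intervals $[b-m+1,b]$ with $b\in\Gamma\setminus\Gamma'$ are disjoint and cover $[m,F-m]$. Each of them contains $\sigma(b)-1$ elements of $S\setminus m\mathbb N$. Therefore
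$$\#\Gamma'=\sum_{b\in\Gamma\setminus\Gamma'}(\sigma(b)-1)\leq-1+\sum_{b\in\Gamma\setminus\Gamma'}\sigma(b).$$
Substituting in \eqref{almost} and using $2m<F$, we obtain \eqref{key}.
\end{proof}

\subsection{Semigroups with $F>3m$}

We now eliminate from \eqref{key} everything except $m$ and $\delta$.

\begin{proposition}\label{deep}
Assume that $F>3m$.
\begin{enumerate}
\item[(i)] If $\delta\geq2m$, then $2\tau(S)\leq\frac12m\delta-\frac{13}{22}m^2$.
\item[(ii)] If $\delta<2m$, then $2\tau(S)\leq z(z-1)+dz+\frac9{22}d^2$, where $d=2\delta-3m$ and $z=2m-\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
In case (i) set $d=m$ and $z=0$. In both cases $m=d+2z$ and $d\leq F-3m+1$. Split $[m,F-m]$ into the consecutive intervals
$$I_1=[m,m+d-1],\qquad I_2=[m+d,F-m-d],\qquad I_3=[F-m-d+1,F-m].$$
The reflection $x\mapsto F-x$ exchanges $I_1$ and $I_3$. It preserves $I_2$, which may be empty, so half of the elements of $I_2$ are gaps. In case (i), $I_2=[2m,F-2m]$ contains $\delta-2m$ gaps. In case (ii), $I_2=[m+d,2m-1]$ contains $z$ gaps.

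Set $E=S\cap I_1$ and $e=\#E$. The elements of $E$ are generators smaller than $F/2$. We have $\sigma(2m-1)=e+z$, and hence $\sigma(F-m)=d+z-e$ by \eqref{sym}. As $\sigma$ is non-decreasing, $2e\leq d$. Set $v=\min\{e,\nu(F-m)\}$. We estimate the contribution of each interval to \eqref{key}.

\medskip\noindent
\emph{The interval $I_1$.} Let $b_1<\dots<b_{d-e}$ be its gaps. Then $\sigma(b_j)=\#(E\cap[m,b_j])\leq e$. Suppose that $b_j+m\notin N$. For $a\in E\cap[m,b_j]$, the number $b_j+m-a$ lies in $[m,b_j]$. It is a gap, since otherwise $b_j+m$ would be an element of $W$ and a sum of two generators. Consequently $\sigma(b_j)\leq j$.

Since $b_j+m\leq F-m$, at most $\nu(F-m)$ indices $j$ satisfy $b_j+m\in N$. If $1\leq i\leq e-v$, then $v=\nu(F-m)$ and $i+v\leq d-e$. So there is some $j\in[i,i+v]$ with $\sigma(b_j)\leq j$, and thus $\sigma(b_i)\leq i+v$. Adding up,
\begin{equation}\label{first}
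\sum_{i=1}^{d-e}\sigma(b_i)\leq e(d-e)-\binom{e-v}2.
\end{equation}

\medskip\noindent
\emph{The interval $I_3$.} Its gaps are the $e$ numbers $F-a$ with $a\in E$, and all but $F-m$ belong to $\Gamma'$. As $\sigma-\frac23\nu$ is non-decreasing, they contribute to the two sums in \eqref{key} at most
\begin{equation}\label{third}
e(d+z-e)-\tfrac23(e-1)v.
\end{equation}
Moreover, $E$ contributes $-e$ to the last term of \eqref{key}. Since $v\leq e$,
$$\binom{e-v}2+\frac23(e-1)v+e=\frac49e^2+\frac12\Big(v-\frac e3\Big)^2+\frac e2-\frac v6\geq\frac49e^2.$$
By \eqref{first} and \eqref{third}, the total contribution of $I_1$ and $I_3$ is therefore at most
\begin{equation}\label{ends}
ez+2ed-\frac{22}9e^2\leq ez+\frac9{22}d^2.
\end{equation}

\medskip\noindent
\emph{The interval $I_2$ in case} (i). By \eqref{sym}, $\sigma(x)+\sigma(x')\leq m$ whenever $x+x'\leq F+m-1$. For an integer $b$, let $b'$ be the unique integer such that
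$$b'\equiv b\bmod m,\qquad F\leq b+b'\leq F+m-1.$$
The map $b\mapsto b'$ is an involution. If $b\in I_2$ is a gap and $2b>F+m-1$, then $F-b\leq b'<b$, so $b'$ is also a gap in $I_2$. We group these gaps into the disjoint pairs $\{b,b'\}$, each of which satisfies $\sigma(b)+\sigma(b')\leq m$. Every remaining gap $b\in I_2$ has $2b\leq F+m-1$, hence $\sigma(b)\leq m/2$. So $I_2$ contributes at most $\frac m2(\delta-2m)$. Adding \eqref{ends}, with $d=m$ and $z=0$, gives (i).

\medskip\noindent
\emph{The interval $I_2$ in case} (ii). The set $E'=S\cap I_2$ consists of $z$ generators, and the gaps of $I_2$ are the numbers $F-a'$ with $a'\in E'$. We have
$$\sum_{a'\in E'}\sigma(F-a')=ez+\#\{(a,a')\in E'\times E'\mid a+a'<F\}.$$
The pairs with $a=a'$ are cancelled by the contribution of $E'$ to the last term of \eqref{key}. So $I_2$ contributes at most $ez+z(z-1)$. Adding \eqref{ends} and using $2e\leq d$ gives (ii).
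\end{proof}

\subsection{The sharp inequality}

For an integer $q$, define
$$\beta(q)=\begin{cases}0,&\text{if } q\leq9,\\ q(q-9)/2,&\text{if } q\geq9.\end{cases}$$
This function is non-decreasing, and it is superadditive on non-negative integers. Note that $x(x-9)\leq2\beta(q)$ for every real number $x$ with $0\leq x\leq q$.

\begin{theorem}\label{semigroup}
Let $S$ be a symmetric semigroup of genus $\delta\geq1$ and multiplicity $m$, and set $q=\min\{\lfloor\delta/3\rfloor,\delta-m\}$. Then
$$\tau(S)+m\leq2\delta+\beta(q).$$
If equality holds, then either $(\delta,m)=(1,2)$, or $(\delta,m)=(3q,2q)$ with $q\geq9$.
\end{theorem}

\begin{proof}
If $\delta=1$, then $S=\langle2,3\rangle$ and $\tau(S)=0$. Assume that $\delta\geq2$ and set $\Phi=2\tau(S)+2m-4\delta$. We must compare $\Phi$ with $2\beta(q)$. Since $F$ is a gap, $F\neq3m$.

\medskip\noindent
\emph{Case $F<3m$.} Here $2\delta\leq3m$, so $q=\delta-m\geq0$ and $\delta\geq3q$. By Lemma~\ref{free},
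$$\Phi\leq q(q-1)-2q-2\delta\leq q(q-9)\leq2\beta(q).$$
Equality forces $\delta=3q$. Then $q>0$, and the last inequality is an equality only for $q\geq9$.

\medskip
In the two remaining cases $q=\lfloor\delta/3\rfloor$, and we show that $\Phi<2\beta(q)$.

\medskip\noindent
\emph{Case $F>3m$ and $\delta<2m$.} In the notation of Proposition~\ref{deep}(ii) we have $d\geq2$, $z\geq1$, $m=d+2z$ and $\delta=2d+3z$. Hence
$$\Phi\leq z^2-9z+dz+\tfrac9{22}d^2-6d.$$
If $d\in\{2,3\}$, set $x=z+d/2$. Then
$$x(x-9)-\Phi\geq\tfrac32d-\tfrac7{44}d^2>0.$$
If $d\geq4$, set $x=z+(2d-2)/3$. Then
$$x(x-9)-\Phi\geq\frac{(d-4)z}3+\frac{7d^2-176d+1276}{198}>0,$$
because the last numerator has negative discriminant. With either choice we have $0\leq x\leq z+\lfloor2d/3\rfloor=q$, so $\Phi<2\beta(q)$.

\medskip\noindent
\emph{Case $\delta\geq2m$.} Here $\delta\geq4$ and $F>3m$. By Proposition~\ref{deep}(i),
$$2\tau(S)+2m\leq\frac12m(\delta+4)-\frac{13}{22}m^2\leq\frac{11}{104}(\delta+4)^2.$$
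So it is enough to prove that
$$416\,\delta+208\,\beta(q)-11(\delta+4)^2>0.$$
For $4\leq\delta\leq29$ we have $\beta(q)=0$. The left-hand side is then concave in $\delta$, with values $960$ and $85$ at the endpoints. For $q\geq10$ and $\delta=3q$, $3q+1$, $3q+2$, it equals respectively
$$5q^2+48q-176,\qquad5q^2-18q+141,\qquad5q^2-84q+436.$$
These polynomials are positive at $q=10$ and increasing from there on.
\end{proof}

\section{Moduli stacks of Gorenstein curves}

We begin with a single singular point. To create it on a smooth curve one chooses $r$ points and an element of $\Gor(\cc)$, so the relevant number of parameters is $\dim\Gor(\cc)+r$.

\begin{theorem}\label{local}
Let $\cc=(c_1,\dots,c_r)$ have sum $2\delta$, assume that $\Gor(\cc)\neq\emptyset$, and set $q=\min\{\lfloor\delta/3\rfloor,\delta-r\}$. Then
$$\dim\Gor(\cc)+r\leq3\delta-1+\beta(q).$$
Equality holds if and only if either $\cc=(1,1)$, which corresponds to the node, or $\cc=(3^{2q})$ with $q\geq9$.
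\end{theorem}

\begin{proof}
The inequality follows from Theorems~\ref{degeneration} and~\ref{semigroup}, since $m\geq r$ and $\beta$ is non-decreasing. The variety $\Gor(1,1)$ is a point. Together with Proposition~\ref{model}, this gives equality in the stated cases.

Conversely, equality forces $m=r$ and equality in Theorem~\ref{semigroup}. If $(\delta,r)=(1,2)$, then $\cc=(1,1)$. Otherwise $(\delta,r)=(3q,2q)$ with $q\geq9$, and $\dim\Gor(\cc)=\delta-1+\binom q2$. Fix $\omega\in\Omega$. By Proposition~\ref{anyomega}, $\dim L(\omega)\geq\binom q2$.

Every $B\in L(\omega)$ satisfies $B=B^\perp\supset(\res+J)^\perp=Q\cap\ker\omega$. If $c_1=1$, this space contains an element $(1,\alpha t_2^{c_2-1},0,\dots,0)$, which does not lie in $\res+J$ because $r\geq3$. This is a contradiction, and in the same way $c_i\geq2$ for all $i$. By Lemma~\ref{lagrangian}, $L(\omega)$ then contains $B_V$ for every $V$ in one of the two families of Lagrangian subspaces of the $2q$-dimensional space $J/Q$.

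Since $JQ=0$, the cubic form $\varphi(v)=\omega(v^3)$ is well defined on $J/Q$. Every isotropic vector is represented by an element $v$ of some algebra $B\in L(\omega)$, and $v^3\in B$ gives $\varphi(v)=0$. Hence $\varphi$ is divisible by the irreducible quadratic form $\omega(v^2)$.

Suppose that $c_i\geq4$ for some $i$. Then $\varphi\neq0$, because its polarization takes the non-zero value $\omega(t_i\cdot t_i\cdot t_i^{c_i-3})$. On the other hand, $t_i^{c_i-2}J^2=0$. So $\varphi$ is invariant under translation by the multiples of the non-zero vector $t_i^{c_i-2}\in J/Q$, and so is every factor of $\varphi$. This is impossible for a non-degenerate quadratic form. Therefore all $c_i\leq3$, and $\sum c_i=3r$ gives $\cc=(3^{2q})$.
\end{proof}

Connected reduced projective curves of arithmetic genus $g$ with at most $\rho$ irreducible components form an algebraic stack of finite type \cite{Hal10}. The Gorenstein curves form an open substack, which is our $\G_g^\rho$. Dimensions are those of algebraic stacks, so automorphisms count negatively.

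\begin{theorem}\label{main}
Let $g\geq2$ and $\rho\geq1$, and set $q=\min\{g-1,\lfloor(g+\rho-1)/3\rfloor\}$.
\begin{enumerate}
\item[(i)] The locus of singular curves in $\G_g^\rho$ has dimension $3g-4+\beta(q)$.
\item[(ii)] If $q\leq9$, then $\dim\G_g^\rho=3g-3$, and the closure of $\mathcal M_g$ is the only irreducible component of this dimension.
\item[(iii)] If $q\geq10$, then $\dim\G_g^\rho=3g-4+q(q-9)/2$. The components of this dimension are in bijection with the unordered lists $(g_1,n_1),\dots,(g_k,n_k)$ of pairs of integers such that
\begin{equation}\label{lists}
k\leq\rho,\quad g_j\geq0,\quad n_j\geq1,\quad\sum_{j=1}^kn_j=2q,\quad\sum_{j=1}^k(g_j-1)=g-1-3q.
\end{equation}
The general curve of such a component has a single singular point, the cone over $2q$ self-associated points of $\mathbb P^{q-1}$. Its normalization has components of genera $g_j$, carrying $n_j$ of the branches.
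\end{enumerate}
\end{theorem}

\begin{proof}
We use the decomposition by combinatorial types of \cite{BGS23}, which we recall. Let $C$ be a curve of $\G_g^\rho$. Its type records the genera $g_1,\dots,g_k$ of the components of the normalization, the conductances $\cc_1,\dots,\cc_h$ of the singular points, and the component on which each branch lies. Write $r_i$ and $\delta_i$ for the invariants of the $i$-th singular point, and $n_j$ for the number of branches on the $j$-th component. Then
\begin{equation}\label{genus}
g-1=\sum_{j=1}^k(g_j-1)+\sum_{i=1}^h\delta_i.
\end{equation}
In particular, there are finitely many types.

Fix a type. Let $\mathcal E$ be the stack parametrizing smooth $n_j$-pointed curves of genus $g_j$, for $1\leq j\leq k$, together with one subalgebra for each $i$. The $i$-th subalgebra lies in the ring of functions on the divisor with multiplicities $\cc_i$ at the corresponding marked points, and is required to belong to $\Gor(\cc_i)$ in local coordinates. Thus $\mathcal E$ is a fiber bundle with fiber $\prod_i\Gor(\cc_i)$ over an irreducible stack of dimension $\sum_j(3g_j-3+n_j)$. This count is also valid for unstable pairs $(g_j,n_j)$. By \eqref{genus},
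\begin{equation}\label{stratum}
\dim\mathcal E=3g-3+\sum_{i=1}^h\big(\dim\Gor(\cc_i)+r_i-3\delta_i\big).
\end{equation}
Pinching the smooth curve along the subalgebras defines a morphism $\mathcal E\to\G_g^\rho$. By Lemma~\ref{dictionary}, its image is the set of curves of the given type. A curve determines all these data canonically, up to the finitely many ways of labelling its components, singular points and branches. So the fibers of the morphism have dimension zero, and its image is constructible of dimension $\dim\mathcal E$.

Set $q_i=\min\{\lfloor\delta_i/3\rfloor,\delta_i-r_i\}$. From \eqref{genus} we get $\sum\delta_i\leq g+\rho-1$. The graph whose vertices are the components and the singular points, and whose edges are the branches, is connected. Hence $\sum r_i\geq k+h-1$, and \eqref{genus} gives
$$\sum_{i=1}^h(\delta_i-r_i+1)\leq g.$$
Each term of this sum is non-negative. It follows from the two inequalities that the sum of the positive $q_i$ is at most $q$, and so $\sum\beta(q_i)\leq\beta(q)$. By \eqref{stratum} and Theorem~\ref{local},
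\begin{equation}\label{final}
\dim\mathcal E\leq3g-3-h+\beta(q).
\end{equation}
This is the upper bound in (i). If $q\leq9$, it is attained by the irreducible curves with one node. Since $\mathcal M_g$ is open in $\G_g^\rho$ and irreducible of dimension $3g-3$, (ii) follows.

Assume now that $q\geq10$, so that $3g-4+\beta(q)>3g-3$. By \eqref{stratum}, \eqref{final} and Theorem~\ref{local}, we have $\dim\mathcal E=3g-4+\beta(q)$ if and only if $h=1$ and $\cc_1=(3^{2q})$. These types are classified by the lists \eqref{lists}. At least one list exists: the number $k=\max\{1,3q+1-g\}$ satisfies $k\leq\rho$, $k\leq2q$ and $g-1-3q+k\geq0$. For each list, $\mathcal E$ is irreducible by Proposition~\ref{model}, which also describes its general singularity. Different lists give disjoint irreducible constructible sets, whose closures are therefore different. This completes the proof of (i) and (iii).
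\end{proof}

\section{Explicit values}

We first record the two extreme cases of Theorem~\ref{main}.

\begin{corollary}\label{integral}
The stack of integral Gorenstein curves of genus $g\geq2$ has a unique component of maximal dimension. For $g\leq29$ it is the closure of $\mathcal M_g$. For $g\geq30$ it has dimension
$$3g-4+\frac{q(q-9)}2=\frac{g^2}{18}+O(g),\qquad q=\lfloor g/3\rfloor,$$
and its general curve has geometric genus $g-3q$.
\end{corollary}

\begin{proof}
Take $\rho=1$. For $q\geq10$, the only list satisfying \eqref{lists} consists of the single pair $(g-3q,2q)$.
\end{proof}

\begin{corollary}
The stack $\G_g=\bigcup_\rho\G_g^\rho$ of all connected reduced Gorenstein curves of genus $g\geq2$ has a unique component of maximal dimension. For $g\leq10$ it is the closure of $\mathcal M_g$. For $g\geq11$ it has dimension $\binom{g-1}2-g$, and its general curve consists of $2g-2$ smooth rational curves through one point.
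\end{corollary}

\begin{proof}
The stacks $\G_g^\rho$ form an increasing open cover of $\G_g$, and $q=g-1$ as soon as $\rho\geq2g-2$. Then \eqref{lists} requires $\sum(g_j-1)=-2q$ with $k\leq2q$. So $k=2q$ and every pair is $(0,1)$. Finally, $3g-4+(g-1)(g-10)/2=\binom{g-1}2-g$.
\end{proof}

\begin{remark}
Mumford's method proves that a curve is not smoothable by placing it in a family of singular curves of dimension at least $3g-3$. By Theorem~\ref{main}(i), reduced Gorenstein families of this size exist exactly for $g\geq11$, the range in which \cite{Ste25} applies the method. Integral ones exist exactly for $g\geq30$. Our results do not exclude non-smoothable components of smaller dimension below these thresholds.
\end{remark}

For $g\geq3$, let $H_g$ be the open subscheme of the Hilbert scheme of $\mathbb P^{g-1}$ parametrizing non-degenerate integral curves of degree $2g-2$ and arithmetic genus $g$. The smooth canonical curves are dense in a component of dimension $g^2+3g-4$.

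\begin{corollary}
We have $\dim H_g=g^2+3g-4$ for $3\leq g\leq29$, and
$$\dim H_g=g^2+3g-5+\frac{q(q-9)}2,\qquad q=\lfloor g/3\rfloor,$$
for $g\geq30$. In both cases there is a unique component of maximal dimension.
\end{corollary}

\begin{proof}
For $C\in H_g$ we have $h^0(\mathcal O_C(1))\geq g$ and $\chi(\mathcal O_C(1))=g-1$. By duality there is a non-zero map from $\mathcal O_C(1)$ to the dualizing sheaf. It is injective, and it is an isomorphism because both sheaves have the same Euler characteristic. So $C$ is Gorenstein and canonically embedded. Hence $H_g$ maps onto the open substack of $\G_g^1$ where the dualizing sheaf is very ample, and $\operatorname{PGL}_g$ acts simply transitively on the points of each fiber.

By a theorem of Rosenlicht \cite{Ros52}, see also \cite{KM09}, the dualizing sheaf of an integral Gorenstein curve of genus at least two is very ample unless the curve has a morphism of degree two to $\mathbb P^1$. No such morphism exists on a general smooth curve of genus $g\geq3$, nor on a curve with more than two branches at a point. So this open substack meets the component of Corollary~\ref{integral}, and $\dim H_g=\dim\G_g^1+g^2-1$.
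\end{proof}

Table~\ref{values} lists some of the dimensions given by Theorem~\ref{main}.

\begin{table}[h]
\begin{tabular}{|c|c|c|c|c|}
\hline
$g$ & $3g-3$ & $\dim\G_g^1$ & $\dim\G_g^{10}$ & $\dim\G_g$\\
\hline
10 & 27 & 27 & 27 & 27\\
11 & 30 & 30 & 30 & 34\\
20 & 57 & 57 & 57 & 151\\
29 & 84 & 84 & 101 & 349\\
30 & 87 & 91 & 112 & 376\\
33 & 96 & 106 & 130 & 463\\
60 & 177 & 286 & 337 & 1651\\
\hline
\end{tabular}
\medskip
\caption{Dimensions of the stacks of reduced Gorenstein curves with one, at most ten, and arbitrarily many irreducible components.}
\label{values}
\end{table}

\end{document}
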